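\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Almost all prime exponents]{Sums of cubes in progression and Fermat equations for almost all prime exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bennett, Patel and Siksek found all perfect powers that are sums of at most $50$ consecutive cubes, using auxiliary primes in the manner of Sophie Germain. We prove that, for any polynomial equation in $\ell$-th powers, suitable auxiliary primes exist for almost all primes $\ell$. For every $d \ge 3$ we obtain a set of primes $\ell$ of Dirichlet density $1$ for which no primitive arithmetic progression of length $d$ has a non-zero $\ell$-th power as the sum of its cubes. We also show that $ax^\ell+by^\ell+cz^\ell=0$ has no solution in non-zero integers for almost all primes $\ell$, unless $a\pm b\pm c=0$. The proofs use descent, Frey--Hellegouarch curves, and a sieve argument based on bilinear estimates of OpenAI and of Fouvry and Radziwi\l\l.
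\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The search for perfect powers among sums of consecutive cubes goes back to Euler and the identity $3^3+4^3+5^3=6^3$. It leads to the case $r=1$ of the equation
\begin{equation}\label{eqn:main}
(x+r)^3+(x+2r)^3+\cdots+(x+dr)^3=y^\ell, \qquad \gcd(x,r)=1,\quad y \ne 0.
\end{equation}
For $r=1$ and $2\le d \le 50$, Stroeker \cite{Stroeker} found the squares, and Bennett, Patel and Siksek \cite{BPS} found all perfect powers. Arg\'aez-Garc\'ia, Patel and their collaborators have since treated $d=3$, $5$, $7$, $9$ with $0<r\le 10^6$ (see \cite{AGP}, \cite{Nine} and the survey \cite{Survey}). These methods need a bound on $r$, because the bound on $\ell$ supplied by linear forms in logarithms grows with $r$. When $r$ is free, \eqref{eqn:main} leads to generalized Fermat equations of signature $(\ell,2\ell,2)$. A Frey--Hellegouarch curve is still available, but the identity
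\[
1^3+2^3+\cdots+d^3=\left(\frac{d(d+1)}{2}\right)^2
\]
gives a member of the same family with good reduction outside $2d(d^2-1)$, and this obstructs the usual comparison of traces.

Most of the ternary equations in \cite{BPS} are eliminated by an idea of Sophie Germain. If $q=k\ell+1$ is prime then there are only $k+1$ distinct $\ell$-th powers modulo $q$, so for small $k$ an equation in $\ell$-th powers is unlikely to be soluble modulo $q$. In \cite[Section 6]{BPS} the primes $q$ are found by computer, one exponent at a time, and a heuristic is given for their existence. In this paper we prove that they exist for almost all exponents. This allows both the length and the common difference in \eqref{eqn:main} to be arbitrary.

Call a set of primes \emph{negligible} if, for every $A>0$, it has $O_A(T/(\log T)^A)$ elements up to $T$. Such a set has natural density $0$ in the primes.

\begin{thm}\label{thm:cubes}
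Let $d \ge 3$, and let $\cL_d$ be the set of primes $\ell$ for which \eqref{eqn:main} has a solution in integers $x$, $r$, $y$. Then
\[
\sum_{\ell \in \cL_d} \frac{1}{\ell}<\infty.
\]
In particular $\cL_d$ has Dirichlet density $0$. If $d$ is even then $\cL_d$ is negligible.
\end{thm}

Both side conditions in \eqref{eqn:main} are needed. A progression symmetric about $0$ gives $y=0$, and for $\ell \ne 3$ any progression can be scaled so that the sum becomes an $\ell$-th power. The length $d=2$ is excluded because $0^3+1^3=1^\ell$.

\medskip

The same method applies to the Fermat equation with coefficients,
\begin{equation}\label{eqn:fermat}
ax^\ell+by^\ell+cz^\ell=0.
\end{equation}
The asymptotic Fermat conjecture predicts that for large $\ell$ every primitive solution has $\lvert xyz\rvert \le 1$. It has been proved for various special families of coefficients (see for example \cite{Kraus97}, \cite{DS}). For odd pairwise coprime $a$, $b$, $c$, Halberstadt and Kraus \cite{HK} excluded a set of exponents of positive density by the symplectic method. For $3x^\ell+4y^\ell+5z^\ell=0$, Freitas and Kraus \cite{FK} reached density $3/8$. We obtain density $1$ whenever there is no obvious solution.

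\begin{thm}\label{thm:fermat}
Let $a$, $b$, $c$ be non-zero integers with $a\pm b\pm c \ne 0$ for all choices of signs. The set of primes $\ell$ for which \eqref{eqn:fermat} has a solution in non-zero integers is negligible.
\end{thm}

If $a \pm b\pm c=0$ then there is such a solution for every odd $\ell$, so the hypothesis cannot be weakened. Theorem~\ref{thm:fermat} is deduced from the following statement, which holds in any number of variables.

\begin{thm}\label{thm:germain}
Let $f \in \Z[x_1,\dotsc,x_n]$ and $\varepsilon>0$. For every prime $\ell$ outside a negligible set, there is a prime $q<\ell^{1+\varepsilon}$ with $q \equiv 1 \pmod{\ell}$ and $q \equiv 3 \pmod 4$ such that, for all integers $x_1,\dotsc,x_n$,
\begin{equation}\label{eqn:implication}
f(x_1^\ell,\dotsc,x_n^\ell)\equiv 0 \pmod{q}
\quad\Longrightarrow\quad
f\left(\left(\frac{x_1}{q}\right),\dotsc,\left(\frac{x_n}{q}\right)\right)=0.
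\end{equation}
\end{thm}

Here $\left(\frac{\cdot}{q}\right)$ is the Legendre symbol. We note three immediate consequences.
\begin{enumerate}
\item[(i)] The set of odd primes $\ell$ for which $f(x_1^\ell,\dotsc,x_n^\ell)=0$ has an integral solution is either the set of all odd primes or negligible, according as $f$ does or does not have a zero in $\{0,\pm1\}^n$.
\item[(ii)] Suppose the integers $a_1,\dotsc,a_n$ satisfy no non-trivial linear relation with coefficients in $\{0,\pm 1\}$. Then, for $\ell$ outside a negligible set, the projective hypersurface $a_1x_1^\ell+\cdots+a_nx_n^\ell=0$ has no points over some $\Q_q$. For $n=3$, Halberstadt and Kraus \cite{HK} predict such a local obstruction for all large $\ell$.
\item[(iii)] The criterion \cite[Lemma 6.1]{BPS} for the equation $ry_2^\ell-sy_1^{2\ell}=t$, with $r$, $s$, $t$ positive, succeeds for $\ell$ outside a negligible set whenever $r \notin\{t,s+t\}$.
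\end{enumerate}

Ankeny and Erd\H{o}s \cite{AE} and Granville \cite{Granville} proved results like (i) and (ii) for almost all \emph{integer} exponents. These say nothing about prime exponents. For prime exponents the model is the work of Adleman and Heath-Brown \cite{AHB} and Fouvry \cite{Fouvry}, who established the first case of Fermat's Last Theorem for infinitely many $\ell$. Our treatment of the unsuitable primes $q$, through norms of sums of roots of unity, follows these authors. The idea of combining an auxiliary prime with a Frey--Hellegouarch curve is due to Kraus \cite{Kraus98}.

What has been missing is a supply of very small primes $q \equiv 1 \pmod \ell$ for almost all primes $\ell$. We provide this in Section~\ref{sec:primes}. The deepest input is a Type~II estimate from a recent preprint of OpenAI \cite{OpenAI}, where it is used to prove the Poisson--Dirichlet law for the prime factors of $q-1$. We quote it as Proposition~\ref{prop:typeII}, and all three theorems depend on it. The Poisson--Dirichlet law itself would not suffice, since it controls the size of the largest prime factor of $q-1$ but not which primes occur. Our results do not show that the exceptional sets are finite.

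\section{Small primes congruent to $1$ modulo $\ell$}\label{sec:primes}

In this section $X$ is a large real number and $L=\log X$. For a finite set $\cE$ of primes we write $\sigma(\cE)=\sum_{\ell \in \cE}1/\ell$. Our aim is the following result.

\begin{prop}\label{prop:primes}
Fix $0<\theta\le 1/300$, $A>0$, and even positive integers $g$, $M$ with $g \mid M$. There is a constant $c_0>0$ such that the following holds for all sufficiently large $X$. Let $\cE$ be a set of primes in $[X^{1-2\theta},X^{1-\theta}]$ with $\sigma(\cE)\ge L^{-A}$. Then there are at least $c_0\,\sigma(\cE)X/L$ primes $q \le 2X+1$ of the form
\begin{equation}\label{eqn:qform}
q=k\ell+1, \qquad \ell \in \cE, \qquad \gcd(k,M)=g, \qquad k \le 2X^{2\theta}.
\end{equation}
\end{prop}

\subsection{Two bilinear estimates}
Write $P^-(n)$ for the least prime factor of $n$, with $P^-(1)=\infty$, and $\tau(n)$ for the number of its divisors. Let
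\[
V(y)=\prod_{p \le y}\left(1-\frac1p\right), \qquad W=\exp(L^{0.24}).
\]
An integer $n$ is \emph{rough} if $P^-(n)>W$. For $m \ge 2$ put
\[
\alpha_m=\mathbf{1}_{m \text{ prime}}-\frac{\mathbf{1}_{m \text{ rough}}}{V(W)\log m}.
\]
Given a positive integer $J$, fix real numbers $0.1<s_1<\cdots<s_J<0.2$. Let $\cP_i$ be the set of primes in $[\exp(L^{s_i}),\exp(2L^{s_i})]$ and let $\cP$ be the union of these sets, which are disjoint for large $X$. Put $V_i=\sum_{p \in \cP_i}1/p$, so that $V_i=\log 2+o(1)$. Let $\omega_i(h)$ be the number of primes of $\cP_i$ dividing $h$, and define
\[
w(h)=\prod_{i=1}^J \frac{2^{1-\omega_i(h)}\,\omega_i(h)}{V_i}.
\]
For large $X$ we have $0 \le w(h) \le 2^J$.

Our first tool is a special case of the ``one-sided marked Type II estimate'' of \cite[Section 3]{OpenAI} (take $q=1/2$, $C=1$, $v=0$ and $K=J$ there).

\begin{prop}[OpenAI]\label{prop:typeII}
Fix $\delta$, $B>0$, and let $J$ be sufficiently large in terms of $\delta$ and $B$. Suppose that $H_1$, $H_2 \ge X^\delta$ and $H_1H_2=X$. Let $I\subset[H_1,2H_1]$ be an interval. Let $\beta_n$ be supported on rough integers in $[H_2,2H_2]$, with $\lvert\beta_n\rvert\le 1$. Let $G$ be a function on the positive integers with $\lvert G(h)\rvert\le 1$ and $G(ph)=G(h)$ for all $h$ and all $p \in \cP$. Then
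\[
\sum_{m \in I}\sum_n \alpha_m\beta_n\, G(mn-1)\,w(mn-1) \ll XL^{-B},
\]
where the implied constant depends only on $\delta$, $B$, $J$ and the $s_i$.
\end{prop}

Our second tool is a special case of \cite[Corollary 1.1]{FR}. Its essential feature is that the moduli go beyond $X^{1/2}$.

\begin{prop}[Fouvry and Radziwi\l\l]\label{prop:FR}
Fix $\varepsilon>0$. Suppose that $X/4\le UY\le 2X$ and $X^\varepsilon \le Y\le X^{1/100}$. Let $\gamma_m$ and $\beta_n$ be bounded sequences supported on $(U,2U]$ and $(Y,2Y]$ respectively. Suppose that $\beta$ satisfies the Siegel--Walfisz condition: for every $B>0$, uniformly in $e$, $t \ge 1$ and $c$ coprime to $e$,
\[
\sum_{\substack{n \equiv c \ (e)\\ (n,t)=1}}\beta_n-\frac{1}{\varphi(e)}\sum_{(n,et)=1}\beta_n \ll_B \tau(t)\,Y(\log Y)^{-B}.
\]
Then, for every $B>0$,
\[
\sum_{e \le X^{0.502}} \Bigg\lvert \sum_{\substack{X<mn\le 2X\\ mn\equiv -1\ (e)}}\gamma_m\beta_n-\frac{1}{\varphi(e)}\sum_{\substack{X<mn\le 2X\\ (mn,e)=1}}\gamma_m\beta_n\Bigg\rvert \ll XL^{-B}.
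\]
\end{prop}

We now set up the proof of Proposition~\ref{prop:primes}. Let $0<\delta<1/1000$ be an absolute constant, to be chosen at the end, and put $z=X^\delta$. Fix $J$ so that Proposition~\ref{prop:typeII} holds with $\delta/2$ in place of $\delta$ and with $B=2A+6$. Implied constants may depend on the fixed parameters unless we say otherwise. They never depend on $\cE$.

Let $G(h)=1$ if $\gcd(h,M)=g$ and $h$ has a prime factor in $\cE$, and let $G(h)=0$ otherwise. For large $X$, no prime of $\cP$ divides $M$ or lies in $\cE$, so $G$ satisfies the hypotheses of Proposition~\ref{prop:typeII}. We shall look for primes in the support of the bounded non-negative sequence
\[
a_N=\begin{cases} G(N-1)\,w(N-1) & \text{if $X<N-1\le 2X$},\\ 0 & \text{otherwise}.\end{cases}
\]
If $a_N \ne 0$ then $N-1=k\ell$ for a unique $\ell \in \cE$, and $X^\theta<k\le 2X^{2\theta}$. Conversely, if $\ell \in \cE$ and $X<k\ell\le 2X$ then $a_{k\ell+1}=b_k$, where
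\[
b_k=w(k)\,\mathbf{1}_{\gcd(k,M)=g}.
\]

\subsection{Distribution in residue classes}
The function $w$ is periodic. Let $\overline{w}$ be its mean value.

\begin{lem}\label{lem:weights}
We have $\overline{w}\asymp 1$. Let $B>0$, let $X^\theta/2\le Y\le X$, and let $I\subset(0,2Y]$ be an interval. Then, uniformly in integers $u \ge 1$ and $c$,
\[
\sum_{\substack{k \in I\\ k \equiv c\ (u)}}w(k)=\frac{\overline{w}\,\lvert I\rvert}{u}+O(YL^{-B}).
\]
\end{lem}
\begin{proof}
The integers having exactly one prime factor in each $\cP_i$ have density at least $V_1\cdots V_J\prod_{p \in \cP}(1-1/p)$, and $w=(V_1\cdots V_J)^{-1}$ on them. Hence
\[
2^J \ge \overline{w}\ge\prod_{p\in\cP}(1-1/p)\gg 1.
\]
The asymptotic formula is trivial for $u>L^B$, so suppose $u \le L^B$. Then $u$ has no prime factor in $\cP$. Write $w(k)=\sum_{s \mid k}\lambda(s)$. Since $w(k)$ depends only on the set of primes of $\cP$ dividing $k$, the function $\lambda$ is supported on products $s$ of distinct primes of $\cP$, and $\lambda(s)\ll\tau(s)$. Moreover $\overline{w}=\sum_s\lambda(s)/s$.

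For such an $s$, the number of $k \in I$ with $s \mid k$ and $k \equiv c \pmod u$ is
\[
\frac{\lvert I\rvert}{su}+O\big(\min\{1,Y/s\}\big).
\]
Put $\kappa=L^{-0.2}$. As $\min\{1,Y/s\}\le (Y/s)^{1-\kappa}$, the total error is
\[
\ll Y^{1-\kappa}\prod_{p \in \cP}(1+2p^{\kappa-1}).
\]
The product is bounded, because $p^\kappa\le \exp(2)$ for $p \in \cP$. Finally $Y^{-\kappa}\ll\exp(-\theta L^{0.8})$, which is $O(L^{-B})$.
\end{proof}

Let $\nu(t)$ be the density of the integers $k$ with $\gcd(k,M)=g$ and $\gcd(k,t)=1$. Put
\[
Z=\overline{w}\,\nu(1)\,\sigma(\cE)X, \qquad \rho(e)=\frac{\nu(e)}{\nu(1)\varphi(e)}, \qquad
r_e=\sum_{e \mid N}a_N-\rho(e)Z.
\]
Thus $Z \asymp \sigma(\cE)X$. By the Chinese remainder theorem $\rho$ is multiplicative, with
\begin{equation}\label{eqn:rho}
\rho(p^j)=\begin{cases} p^{-j} & \text{if $p \nmid M$},\\ 0 & \text{if $p \mid g$},\\ 1/\varphi(p^j) & \text{if $p \mid M$ and $p \nmid g$}.\end{cases}
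\end{equation}

\begin{lem}\label{lem:typeI}
For every $B>0$ we have $\displaystyle\sum_{e \le X^{0.502}}\tau(e)\lvert r_e\rvert\ll XL^{-B}$.
\end{lem}
\begin{proof}
Let $I$ and $Y$ be as in Lemma~\ref{lem:weights}, and let $c$ be coprime to $e$. We claim that
\begin{equation}\label{eqn:SW}
\sum_{\substack{k \in I,\ k \equiv c\ (e)\\ (k,t)=1}}b_k=\frac{\overline{w}\,\nu(et)}{\varphi(e)}\lvert I\rvert+O\big(\tau(t)YL^{-B}\big).
\end{equation}
Detect the condition $(k,t)=1$ by M\"obius inversion and split $k$ into classes modulo $M$. This expresses the left-hand side as a signed sum of $O(\tau(t))$ sums of $w$ over residue classes. By Lemma~\ref{lem:weights}, the main term is $\overline{w}\lvert I\rvert$ times the density of the $k$ with $k \equiv c \pmod e$, $(k,t)=1$ and $\gcd(k,M)=g$. Multiplication by units modulo $etM$ shows that this density is the same for all $c$ coprime to $e$. It therefore equals $\nu(et)/\varphi(e)$, which proves \eqref{eqn:SW}.

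Comparing \eqref{eqn:SW} for the pairs $(e,t)$ and $(1,et)$, we see that $b_k$ satisfies the Siegel--Walfisz condition on $(Y,2Y]$. Split $\ell$ and $k$ into dyadic ranges. Only $O(L)$ pairs of ranges contribute, and Proposition~\ref{prop:FR} applies to each, with $\gamma$ the indicator function of $\cE$ and $\beta=b$. Every $\ell \in \cE$ exceeds $X^{0.502}$ and so is coprime to $e$. Thus, up to errors whose absolute values sum to $O(XL^{-B})$, we may replace $\sum_{e \mid N}a_N$ by
\[
\frac{1}{\varphi(e)}\sum_{\ell \in \cE}\ \sum_{\substack{X/\ell<k\le 2X/\ell\\ (k,e)=1}}b_k
=\rho(e)Z+O\left(\frac{\tau(e)}{\varphi(e)}XL^{-B}\right).
\]
Here we have used \eqref{eqn:SW} again, and $\sigma(\cE)\ll 1$. As $B$ is arbitrary, $\sum\lvert r_e\rvert\ll XL^{-B}$ for every $B$. The factor $\tau(e)$ can now be inserted by Cauchy's inequality and the trivial bound $r_e \ll X/e$.
\end{proof}

Next we put Proposition~\ref{prop:typeII} in the form that we need.

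\begin{lem}\label{lem:replace}
We have
\[
\sum_{m>z}\ \sum_{\substack{n>1\\ P^-(n)>z}}\alpha_m\,(\log m)\,a_{mn}\ll XL^{-A-1}.
\]
\end{lem}
\begin{proof}
Only $z<m\le 3X/z$ contribute, and for these $\lvert\alpha_m\rvert\le 1$. Cover this range by $O(L^{A+4})$ disjoint intervals $(H,H(1+L^{-A-3})]$ with $z \le H\le 3X/z$. On each interval replace $\log m$ by $\log H$, and replace the condition $X<mn-1\le 2X$ in the definition of $a_{mn}$ by $X<Hn\le 2X$.

There are $O(XL)$ pairs $(m,n)$, so the first change costs $O(XL^{-A-2})$. The second affects $O(XL^{-A-3}/m+1)$ values of $n$ for each $m$, and so costs $O(XL^{-A-1}+XL/z)$. Each interval now contributes $\log H$ times a sum of the kind in Proposition~\ref{prop:typeII}, with $H_1=H$ and $H_2=X/H$ both at least $X^{\delta/2}$. These contributions total $O(L^{A+5}\cdot XL^{-2A-6})$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:primes}: the sieve}
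Let
\[
\Sigma_0=\sum_{N \text{ prime}}a_N\log N, \qquad
\Sigma_1=\sum_{P^-(N)>z}a_N\log N,
\]
and
\[
\Sigma_2=\frac{1}{V(W)}\sum_{\substack{m>z\\ m \text{ rough}}}\ \sum_{\substack{n>1\\ P^-(n)>z}}a_{mn}.
\]
In $\Sigma_1$ write $\log N=\sum_{mn=N}\Lambda(m)$, where $\Lambda$ is the von Mangoldt function. The proper prime powers $m$ contribute $O(XL/z)$. The terms with $m$ prime and $n=1$ give $\Sigma_0$. By Lemma~\ref{lem:replace}, those with $m$ prime and $n>1$ give $\Sigma_2+O(XL^{-A-1})$. Hence
\begin{equation}\label{eqn:difference}
\Sigma_0=\Sigma_1-\Sigma_2+O(XL^{-A-1}).
\end{equation}

We evaluate $\Sigma_1$ and $\Sigma_2$ by the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}, with level $X^{0.001}$. Put
\[
\sS=\prod_{p \mid M}\frac{1-\rho(p)}{1-1/p}, \qquad \eta=\exp\left(-\frac{1}{1000\,\delta}\right).
\]
Since $g$ is even, \eqref{eqn:rho} gives $\rho(p)\le\min\{1/2,1/(p-1)\}$ for all $p$. In particular $\sS>0$. If $u$ is rough then it is coprime to $M$, so $\rho(ue)=\rho(e)/u$ for all $e$. Therefore, for rough $u \le 3\sqrt{X}$ and $y \in\{W,z\}$,
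\begin{equation}\label{eqn:fundamental}
\sum_{P^-(v)>y}a_{uv}=\frac{\sS Z\,V(y)}{u}\big(1+O(\eta)\big)+O\Bigg(\sum_{e \le X^{0.001}}\lvert r_{ue}\rvert\Bigg),
\end{equation}
with absolute implied constants. By Lemma~\ref{lem:typeI}, the last term contributes $O(XL^{-A-1})$ even after summation over $u$ and multiplication by $L$ or by $1/V(W)$. This is $o(Z)$, because $\sigma(\cE)\ge L^{-A}$. All the terms $O(\eta/\delta)$ below have absolute implied constants.

By Mertens' theorem, $V(z)L=C/\delta+o(1)$, where $C=\exp(-\gamma)$ and $\gamma$ is Euler's constant. Since $\log N=L+O(1)$, the case $u=1$, $y=z$ of \eqref{eqn:fundamental} gives
\begin{equation}\label{eqn:S1}
\Sigma_1=\sS Z\left(\frac{C}{\delta}+O(\eta/\delta)+o(1)\right).
\end{equation}
Every non-zero term of $\Sigma_2$ has $mn>X$, so the terms fall into three disjoint classes.
\begin{itemize}
\item Suppose $m \le\sqrt{X}$, so that the condition $n>1$ is automatic. We apply \eqref{eqn:fundamental} with $u=m$ and $y=z$. By the fundamental lemma and partial summation, the sum of $1/m$ over rough $m\in(z,\sqrt X]$ is $(1/2-\delta+o(1))V(W)L$. These terms therefore contribute
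\[
\sS Z\left(\frac{C}{2\delta}-C+O(\eta/\delta)+o(1)\right).
\]
\item Suppose $n \le \sqrt{X}$, so that the condition $m>z$ is automatic. We apply \eqref{eqn:fundamental} with $u=n$ and $y=W$. Let $\varpi$ be Buchstab's function. By \cite[Chapter III.6]{Tenenbaum}, for $t \ge z$,
\[
\#\{n \le t : P^-(n)>z\}=\frac{t\,\varpi(\log t/\log z)-z}{\log z}+O\left(\frac{t}{(\log z)^2}\right).
\]
Moreover $\varpi(2)=1/2$, $(s\varpi(s))'=\varpi(s-1)$ for $s>2$, and $\varpi(s)=C+O(\exp(-s))$. With $s=1/(2\delta)$, partial summation gives
\[
\sum_{\substack{1<n\le\sqrt{X}\\ P^-(n)>z}}\frac1n=\int_1^s\varpi(t)\,dt+o(1)=(s+1)\varpi(s+1)-1+o(1).
\]
These terms therefore contribute
\[
\sS Z\left(\frac{C}{2\delta}+C-1+O(\eta/\delta)+o(1)\right).
\]
\item Suppose $m$, $n>\sqrt{X}$. Then $n \le 3\sqrt{X}$, and the sum of $1/n$ over such $n$ with $P^-(n)>z$ is $O(1/L)$. Dropping the condition $m>\sqrt X$ and applying \eqref{eqn:fundamental} with $u=n$ and $y=W$, we see that these terms contribute $o(Z)$.
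\end{itemize}
Substituting these estimates and \eqref{eqn:S1} into \eqref{eqn:difference}, we obtain
\[
\Sigma_0=\sS Z\,\big(1+O(\eta/\delta)+o(1)\big).
\]
As $\eta/\delta\to 0$ when $\delta \to 0$, we can fix an absolute $\delta$ for which $\Sigma_0\ge\sS Z/2$ when $X$ is large. Each term of $\Sigma_0$ is $O(L)$, and each non-zero term comes from a prime of the form \eqref{eqn:qform}. This proves Proposition~\ref{prop:primes}. \qed

\medskip

\noindent\textbf{Remark.} Let $\cL$ be a set of primes and put $\cE_X=\cL\cap[X^{1-2\theta},X^{1-\theta}]$. The number of elements of $\cL$ up to $T=X^{1-\theta}$ is at most $X^{1-2\theta}+T\sigma(\cE_X)$. So to prove that $\cL$ is negligible, it is enough to show for each $A$ that $\sigma(\cE_X)<L^{-A}$ when $X$ is large.

\section{A criterion modulo an auxiliary prime}\label{sec:criterion}

The previous section provides many primes $q=k\ell+1$ with $k$ small. We now show that very few of them can violate \eqref{eqn:implication}. We write $\mu_k$ for the group of $k$-th roots of unity in $\overline{\Q}$, and we use the following theorem of Mann \cite{Mann}.

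\begin{prop}[Mann]\label{prop:Mann}
Suppose $c_1\zeta_1+\cdots+c_t\zeta_t=0$, where the $c_i$ are non-zero rationals and the $\zeta_i$ are roots of unity, and suppose that no non-empty proper subsum vanishes. Then the order of each $\zeta_i/\zeta_j$ divides the product of the primes up to $t$.
\end{prop}

\begin{lem}\label{lem:criterion}
Let $f \in \Z[x_1,\dotsc,x_n]$ have $t\ge 1$ monomials, and let $M=4\prod_{2<p\le t}p$. For each positive integer $k$ with $\gcd(k,M)=2$ there is a non-zero integer $R_k$, with $\log\lvert R_k\rvert\ll_f k^n$, such that \eqref{eqn:implication} holds whenever $\ell$ and $q=k\ell+1$ are prime and $q \nmid R_k$.
\end{lem}
\begin{proof}
Let $R_k$ be the product of $f(\xi)$ over those $\xi \in (\mu_k\cup\{0\})^n$ with $f(\xi)\ne0$. It is a non-zero algebraic integer fixed by Galois, and so lies in $\Z$. It has at most $(k+1)^n$ factors, each of absolute value $O_f(1)$.

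Suppose $q \nmid R_k$ and $f(x_1^\ell,\dotsc,x_n^\ell)\equiv 0\pmod q$. Let $\fq$ be a prime of $\Q(\mu_k)$ above $q$. Each $x_i^\ell$ is a root of $T^{k+1}-T$ modulo $q$, so $x_i^\ell\equiv\xi_i \pmod \fq$ for some $\xi_i \in \mu_k\cup\{0\}$. Then $f(\xi)\equiv 0\pmod\fq$, and $q \nmid R_k$ forces $f(\xi)=0$.

As $k/2$ is odd, we can write $\xi_i=\epsilon_i\zeta_i$ with $\epsilon_i\in\{0,\pm1\}$ and $\zeta_i \in \mu_{k/2}$. Here
\[
\epsilon_i=\xi_i^{k/2}\equiv x_i^{(q-1)/2}\pmod\fq,
\]
so $\epsilon_i=\left(\frac{x_i}{q}\right)$. In multi-index notation, if $f=\sum c_jx^j$ then $\sum (c_j\epsilon^j)\zeta^j=0$. Discard the zero terms and split the rest into minimal vanishing subsums. No prime up to $t$ divides $k/2$, so Proposition~\ref{prop:Mann} shows that the roots of unity $\zeta^j$ in any one subsum are all equal. The numbers $c_j\epsilon^j$ in each subsum therefore add up to $0$. Hence $f(\epsilon)=0$.
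\end{proof}

\subsection{Proof of Theorem~\ref{thm:germain}}
We may suppose $f \ne 0$. Take $M$ as in Lemma~\ref{lem:criterion} and $g=2$. Choose $0<\theta\le1/300$ with $2\theta(n+1)\le 1/2$ and $(1-2\theta)(1+\varepsilon)>1$. Let $\cE$ be the set of primes $\ell\in[X^{1-2\theta},X^{1-\theta}]$ for which there is no $q$ as in the theorem.

For large $X$, every prime $q \le 2X+1$ of the form \eqref{eqn:qform} satisfies $q<\ell^{1+\varepsilon}$ and $q \equiv 3\pmod 4$. By the definition of $\cE$ and Lemma~\ref{lem:criterion}, it must divide $R_k$. The number of such primes is therefore
\[
\ll\sum_{k \le 2X^{2\theta}}k^n\ll X^{1/2}.
\]
If $\sigma(\cE)\ge L^{-A}$ and $X$ is large, this contradicts Proposition~\ref{prop:primes}. The theorem follows from the remark ending Section~\ref{sec:primes}. \qed

\section{Frey--Hellegouarch curves at the auxiliary prime}\label{sec:Frey}

Congruences alone cannot prove Theorems~\ref{thm:cubes} and~\ref{thm:fermat}. For example, when $a=b$ the point $(1,-1,0)$ solves \eqref{eqn:fermat} modulo every prime. In such cases the auxiliary prime only tells us that it divides one of the unknowns. It is then a prime of multiplicative reduction for a Frey--Hellegouarch curve, and the next lemma shows that this is very restrictive. The argument is standard; compare \cite{Kraus97}, \cite[Section 7]{BPS} and \cite{MJ}.

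\begin{lem}\label{lem:Frey}
Let $S$ be a finite set of primes containing $2$, and let $\cQ$ be a set of primes disjoint from $S$. There are a constant $\ell_0$ and a finite set $\cF$ of elliptic curves over $\Q$ with the following property. Let $\ell>\ell_0$ be prime, and let $E/\Q$ be an elliptic curve with minimal discriminant $\Delta_E$ such that
\begin{enumerate}[(i)]
\item $E$ is semistable at $p$ and $\ell \mid \ord_p(\Delta_E)$, for all $p \notin S$;
\item $4 \mid \#E(\F_p)$ for all $p \in \cQ$ at which $E$ has good reduction.
\end{enumerate}
Suppose $E$ has multiplicative reduction at a prime $q \in \cQ$ with $q \equiv 1\pmod\ell$ and $q<\ell^{3/2}$. Then $q \equiv 1\pmod 4$, and $a_q(F)=\pm2$ for some $F \in \cF$.
\end{lem}
\begin{proof}
Take $\ell_0$ larger than $163$ and than every prime of $S$. By Mazur's theorem \cite{Mazur}, $E[\ell]$ is irreducible. We apply modularity \cite{Wiles}, \cite{BCDT} and Ribet's theorem \cite{Ribet}, in the form given in \cite{Siksek}. By (i), there are a weight $2$ newform $f$ with trivial character and level dividing $\prod_{p \in S}p^8$, and a prime $\mathfrak{l}\mid\ell$ of its coefficient field, such that for $p \notin S\cup\{\ell\}$,
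\begin{equation}\label{eqn:traces}
a_p(f)\equiv\begin{cases} a_p(E) \pmod{\mathfrak l} & \text{if $E$ has good reduction at $p$},\\ \pm(p+1)\pmod{\mathfrak l} & \text{otherwise}.\end{cases}
\end{equation}
There are only finitely many possibilities for $f$.

Call $p \notin S$ a \emph{witness} for $f$ if $a_p(f)\notin\Z$, or if $p \in \cQ$ and $a_p(f)\not\equiv p+1\pmod 4$. The integer on the right of \eqref{eqn:traces} has absolute value at most $p+1$. If $p \in \cQ$ then it is congruent to $p+1$ modulo $4$, by (ii) and because $p$ is odd. So if $p$ is a witness, either $\ell=p$ or $\ell$ divides the norm of one of finitely many non-zero algebraic integers depending only on $f$ and $p$. Fixing one witness for each form that has one, and enlarging $\ell_0$, we may suppose that $f$ has no witness. Then $f$ is rational and corresponds to an elliptic curve $F$. We let $\cF$ contain one curve for each such form.

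By \eqref{eqn:traces}, $a_q(F)\equiv\pm(q+1)\equiv\pm2\pmod\ell$. Since $\lvert a_q(F)\rvert\le 2\sqrt q<\ell-2$, we have $a_q(F)=\pm2$. As $q \in \cQ$ is not a witness, $q+1\equiv 2\pmod 4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fermat}}
Let $S$ be the set of primes dividing $2abc$ and let $\cQ$ be its complement. Apply Theorem~\ref{thm:germain} to $ax_1+bx_2+cx_3$ with $\varepsilon=1/2$. Let $\ell>\ell_0$ be a prime outside the resulting negligible set, and let $q \equiv 3\pmod 4$ be the prime which that theorem provides. Note that $q \in \cQ$, since $q>\ell_0$.

Suppose \eqref{eqn:fermat} has a solution with $xyz \ne 0$. We may assume $\gcd(x,y,z)=1$. Since $a\pm b\pm c\ne 0$, it follows from \eqref{eqn:implication} that $q \mid xyz$. The curve
\[
E \; : \; Y^2=X(X-ax^\ell)(X+by^\ell)
\]
has invariants
\[
\Delta=16(abc)^2(xyz)^{2\ell}, \qquad c_4=16(c^2z^{2\ell}-abx^\ell y^\ell).
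\]
A prime $p \notin S$ dividing $\Delta$ divides exactly one of $x$, $y$, $z$, and so does not divide $c_4$. Hence $E$ satisfies (i) and has multiplicative reduction at $q$. It satisfies (ii) because its $2$-torsion is rational. Lemma~\ref{lem:Frey} gives $q \equiv 1\pmod 4$, a contradiction. \qed

\section{Descent for sums of cubes}\label{sec:descent}

We return to \eqref{eqn:main}, with $d \ge 3$ fixed. Write
\[
D=d^2-1,\qquad m=2x+(d+1)r,\qquad n=x^2+(d+1)xr+\frac{d(d+1)}{2}r^2.
\]
The homogeneous forms of the identities in \cite[Section 1]{BPS} turn \eqref{eqn:main} into
\begin{equation}\label{eqn:mn}
dmn=2y^\ell, \qquad 4n-m^2=Dr^2.
\end{equation}
To obtain a linear relation among three near $\ell$-th powers, we factor $n$ over $K=\Q(\sqrt{-D})$. The number $\omega=(d+1+\sqrt{-D})/2$ has trace $d+1$ and norm $d(d+1)/2$, so it is an algebraic integer. Put
\[
\lambda_1=x+r\omega,\qquad\lambda_2=x+r\overline{\omega},\qquad\lambda_3=-m.
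\]
Then $\lambda_1\lambda_2=n$ and
\begin{equation}\label{eqn:lambda}
\lambda_1+\lambda_2+\lambda_3=0,\qquad \lambda_1\lambda_2\lambda_3=-\frac{2}{d}\,y^\ell \ne 0.
\end{equation}
An ideal dividing two of the $\lambda_i$ divides all three. It then divides both $\lambda_1-\lambda_2=r\sqrt{-D}$ and $\omega\lambda_2-\overline{\omega}\lambda_1=x\sqrt{-D}$, and hence divides $\sqrt{-D}$. In particular, every common prime factor of $m$ and $n$ divides $D$.

\begin{lem}\label{lem:descent}
There is a finite set $\mathcal{A}_d$ of triples $(\fa_1,\fa_2,\fa_3)$ of fractional ideals of $K$, supported on the primes dividing $2dD$, with the following properties.
\begin{enumerate}[(i)]
\item For every solution of \eqref{eqn:main} there is a triple in $\mathcal{A}_d$ such that $(\lambda_i)=\fa_i\fb_i^\ell$ for some fractional ideals $\fb_1$, $\fb_2$, $\fb_3$.
\item There is a prime $\fp_0$ of $K$ such that, in each triple, one ideal has negative valuation at $\fp_0$ and the other two have valuation $0$.
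\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal{A}_d$ consist of the triples whose valuations at each prime $\fp$ are, in some order,
\[
u,\quad u,\quad \ord_\fp(2/d)-2u, \qquad\text{for some integer } 0\le u\le\ord_\fp(\sqrt{-D}).
\]
These valuations vanish for $\fp\nmid 2dD$, so $\mathcal{A}_d$ is finite.

Given a solution, the two smallest of the $\ord_\fp(\lambda_i)$ are equal, by the first equation in \eqref{eqn:lambda}. We have seen that their common value $u$ is at most $\ord_\fp(\sqrt{-D})$. By the second equation, the remaining valuation is congruent to $\ord_\fp(2/d)-2u$ modulo $\ell$. This proves (i).

Since $d \ge 3$, there is a prime $\fp_0$ with $\ord_{\fp_0}(2/d)<0$. It divides $d$ and so does not divide $D$. Thus $u=0$ at $\fp_0$, which gives (ii).
\end{proof}

The set $\mathcal{A}_d$ does not depend on $\ell$. This lets us prove an analogue of Lemma~\ref{lem:criterion}, in which property (ii) takes the place of Mann's theorem.

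\begin{lem}\label{lem:criterioncubes}
For each $k \ge 1$ there is a non-zero integer $R_k'$, with $\log\lvert R_k'\rvert\ll_d k^4$, having the following property. Let $(x,r,y)$ be a solution of \eqref{eqn:main} with exponent $\ell$. Let $q=k\ell+1$ be a prime that splits in $K$ and does not divide $2dDR_k'$. Then $q \mid y$.
\end{lem}
\begin{proof}
Let $h$ be the class number of $K$. For each triple in $\mathcal{A}_d$, choose generators $\gamma_i$ of $\fa_i^h$ and algebraic numbers $\beta_i$ with $\beta_i^h=\gamma_i$. Let $K'$ be the extension of $K$ generated by all these $\beta_i$, and let $t$ be a positive integer such that every $t\beta_i$ is integral. Consider the algebraic integers
\begin{equation}\label{eqn:sums}
t(\beta_1\zeta_1+\beta_2\zeta_2+\beta_3\zeta_3),\qquad \zeta_1,\zeta_2,\zeta_3\in\mu_{12hk}.
\end{equation}
By Lemma~\ref{lem:descent}(ii), at a prime above $\fp_0$ one of the three terms has strictly smaller valuation than the other two. So none of the numbers \eqref{eqn:sums} is zero. Let $R_k'$ be the product of their norms from $K'(\mu_{12hk})$ to $\Q$, taken over all triples in $\mathcal{A}_d$ and all choices of the $\zeta_i$. There are $O(k^3)$ factors, the field has degree $O(k)$, and all conjugates of \eqref{eqn:sums} are $O(1)$. Hence $\log\lvert R_k'\rvert\ll k^4$.

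Now suppose that $q$ splits in $K$ and $q \nmid 2dDy$. Take the triple given by Lemma~\ref{lem:descent}(i), and let $\eta_i$ generate $\fb_i^h$. Every unit of $K$ has order dividing $12$, so
\[
\lambda_i^{12h}=\gamma_i^{12}\eta_i^{12\ell}.
\]
Let $\fq$ be a prime of $K'(\mu_{12hk})$ above $q$. The numbers $\lambda_i$, $\beta_i$, $\eta_i$ are units at $\fq$. Since $\eta_i \in K$ and $q$ splits in $K$, the residue of $\eta_i$ lies in $\F_q^*$. Therefore
\[
(\lambda_i/\beta_i)^{12hk}=\eta_i^{12(q-1)}\equiv 1\pmod\fq,
\]
and so $\lambda_i\equiv\beta_i\zeta_i\pmod\fq$ for some $\zeta_i\in\mu_{12hk}$. By \eqref{eqn:lambda}, $\fq$ divides one of the numbers \eqref{eqn:sums}. Thus $q \mid R_k'$.
\end{proof}

\section{Completing the proof of Theorem~\ref{thm:cubes}}\label{sec:complete}

Lemma~\ref{lem:criterioncubes} forces nearly every auxiliary prime to divide $y$. It remains to combine this with Lemma~\ref{lem:Frey} and to count.

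\subsection{The Frey--Hellegouarch curve}
Let $S$ be the set of primes dividing $2dD$, and let $\cQ$ be the set of primes outside $S$ that split in $K$. To a solution of \eqref{eqn:main} we attach the curve
\[
E \; : \; Y^2=X(X^2-DrX+Dn).
\]
By \eqref{eqn:mn}, the quadratic factor has discriminant $-Dm^2$, and
\[
\Delta=-16D^3m^2n^2=-\frac{64D^3}{d^2}\,y^{2\ell},\qquad c_4=16D(n-m^2).
\]
A prime $p \notin S$ dividing $y$ divides exactly one of $m$ and $n$, and so does not divide $c_4$. Thus $E$ has multiplicative reduction at every such prime, and satisfies condition (i) of Lemma~\ref{lem:Frey}. Its $2$-torsion is defined over $K$, so it also satisfies (ii). Let $\cF$ be the finite set of curves provided by that lemma.

Take $\theta=1/300$ and $\cE=\cL_d\cap[X^{1-2\theta},X^{1-\theta}]$, with $X$ large. The number of primes dividing some $R_k'$ with $k \le 2X^{2\theta}$ is $O(X^{10\theta})$, and $2X+1<\ell^{3/2}$ for all $\ell \in \cE$. Lemmata~\ref{lem:criterioncubes} and~\ref{lem:Frey} now show that, with $O(X^{1/2})$ exceptions, every prime $q \le 2X+1$ of the form \eqref{eqn:qform} that splits in $K$ satisfies
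\begin{equation}\label{eqn:conclusion}
q \equiv 1 \pmod 4 \qquad\text{and}\qquad a_q(F)=\pm2 \ \text{ for some $F \in \cF$}.
\end{equation}

\subsection{Even lengths}
Suppose $d$ is even. Then $D \equiv 3\pmod 4$, so $K\subset\Q(\mu_D)$. Take $M=4D$ and $g=2D$. Every prime of the form \eqref{eqn:qform} is then $1$ modulo $D$ and $3$ modulo $4$. It splits in $K$ and violates \eqref{eqn:conclusion}, so there are only $O(X^{1/2})$ such primes up to $2X+1$. By Proposition~\ref{prop:primes}, for each $A$ we have $\sigma(\cE)<L^{-A}$ when $X$ is large. Hence $\cL_d$ is negligible.

\subsection{Arbitrary lengths}
For any $d \ge 3$, take $M=g=4D$. Every prime of the form \eqref{eqn:qform} splits in $K$, since $K \subset\Q(\mu_{4D})$. This time we use the second condition in \eqref{eqn:conclusion}. For every elliptic curve $F/\Q$,
\[
\#\{q \le T : a_q(F)=\pm 2\}\ll_F \frac{T}{(\log T)^{6/5}}.
\]
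If $F$ has no complex multiplication, this follows from a theorem of Serre \cite[Th\'eor\`eme 20]{Serre}, which allows any exponent below $5/4$. If $F$ has complex multiplication by the field of discriminant $-D_0$, then $a_q(F)=\pm2$ implies that $4q-4$ is $D_0$ times a square, and the count is $O(\sqrt T)$.

There are therefore $O(X/L^{6/5})$ primes $q \le 2X+1$ of the form \eqref{eqn:qform}. By Proposition~\ref{prop:primes} with $A=1$, either $\sigma(\cE)<1/L$ or $\sigma(\cE)X/L\ll X/L^{6/5}$. In both cases
\[
\sigma(\cE)\ll(\log X)^{-1/5}.
\]
Finally, let $\kappa=(1-\theta)/(1-2\theta)>1$ and $X_j=\exp(\kappa^j)$. The intervals $[X_j^{1-2\theta},X_j^{1-\theta}]$ cover all large real numbers, and so
\[
\sum_{\ell \in \cL_d}\frac1\ell\ll 1+\sum_{j \ge 1}\kappa^{-j/5}<\infty.
\]
Theorem~\ref{thm:cubes} follows. \qed

\end{document}
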